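\documentclass[aps,prb,preprint]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\stmt}[1]{\medskip\noindent{\bf #1.}\ }
\newcommand{\pf}{\smallskip\noindent{\it Proof.}\ }
\newcommand{\eop}{\hfill$\square$\medskip}

\begin{document}

\title{Rigidity of the $3D$ Random Field $XY$ Model Beyond the Imry-Ma Length}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove two theorems about the 3D random field $XY$ model on
$L\times L\times L$ simple cubic lattices. At every temperature and
field strength $h$, with high probability, no set of vortex loops can
gain more pinning free energy than its total length times a power of
$\ln L$. For small $h$ and $T\le h^{3/2}$, the equilibrium state has no
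vortices and keeps the full twist stiffness up to
$L=h^{-2}\exp[(\ln 1/h)^{1/13}]$, although the magnetization is lost
once $L\gg h^{-2}$. Thus there is a rigid, unmagnetized state far beyond
the Imry-Ma length. Whether it survives as $L\to\infty$ at fixed $h$
remains open.
\end{abstract}

\maketitle

\section{Introduction}

In 2007 Fisch\cite{Fis07} computed the structure factor of the
three-dimensional (3D) random field $XY$ model by Monte Carlo, at $L=64$.
He concluded that a distinct low-temperature state exists, contrary to
the Imry-Ma picture, and that it appears to be ferromagnetic. Here we
prove that at weak field there is such a state, over a range of sizes
which exceeds the Imry-Ma length by a diverging factor. It is rigid and
free of vortices, but it is not ferromagnetic.

We use a periodic lattice with $V=L^3$ sites $x$ and links $l$, where
$L\ge4$ is a power of 2. In units of the exchange constant,
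\begin{equation}
 H_\theta(\phi)=\sum_l\big[1-\cos(\nabla\phi+A)_l\big]
   -h\sum_x\cos(\phi_x-\theta_x) .
\end{equation}
The $\theta_x$ are independent and uniform on the circle. The field $A$
imposes a twist $\Theta$, with $|\Theta|\le2\pi$: it equals $\Theta/L$ on
links in direction 1, and zero on the others. Let
$F_\Theta(\theta)=-T\ln\int e^{-H_\theta/T}d\phi$, or $\min H_\theta$ at
$T=0$. We write $\langle\cdot\rangle$ for the thermal average, $\EE$ for
the average over $\theta$, and $M=V^{-1}\sum_xe^{i\phi_x}$. The letters
$C$ and $c$ denote positive absolute constants.

Larkin\cite{Lar70} and Imry and Ma\cite{IM75} argued that ferromagnetic
order is lost at the length
\[
 \xi=\max(1,h^{-2}) .
\]
Aizenman and Wehr\cite{AW90} proved the absence of magnetization in
dimensions $d\le4$. Dario, Harel and Peled\cite{DHP} obtained a power-law
bound in 3D, for Gaussian fields. These theorems do not say whether any
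order remains beyond $\xi$. Later simulations\cite{Fis19} were read as
evidence for a glassy transition.

Giamarchi and Le Doussal\cite{GD95} and Gingras and Huse\cite{GH96}
proposed that the state beyond $\xi$ is a vortex-free ``Bragg glass''.
Kierfeld, Nattermann and Hwa\cite{KNH97} and Fisher\cite{DSF97} argued for
its stability. Fisher's analysis is the closest to ours. It compares the
cost $r\ln r$ of a vortex loop of size $r$ with the pinning energy gained
at each scale, assuming scaling laws for the glass. Without such
assumptions, the usual estimate of the gain is $hr^{3/2}$, which exceeds
the cost already at $r\sim\xi\ln^2\xi$. We know of no earlier proof that
the model stays free of vortices, or rigid, beyond $\xi$.

To state the results we need some notation. For a link field $m$, let
$dm$ be its curl and $\bar m\in\mathbb R^3$ its spatial mean. We write
$|\cdot|_1$ and $\|\cdot\|$ for the $\ell^1$ and $\ell^2$ norms. If
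$\Gamma$ is the lattice Green's function on fields of mean zero, then
\begin{equation}
 m=\nabla\Phi(m)+\Pi m+\bar m,\qquad
 \Phi(m)=\Gamma\nabla^*m,\qquad \Pi m=d^*\Gamma dm ,
\end{equation}
and the three terms are orthogonal. Put $Pm=\Pi m+\bar m$. We will use
the standard bounds $|\nabla^j\Gamma(x)|\le C(1+|x|)^{-1-j}$ for $j=1,2$,
which are uniform in $L$.

An integer field $m$ is a surface on the dual lattice, and its boundary
$dm$ is a set of vortex loops. Define
\begin{equation}
 \vartheta_m=2\pi\Phi(m),\qquad \cL(m)=|dm|_1+L^2|\bar m| .
\end{equation}
Up to sign, $\vartheta_m$ is the harmonic phase field of these loops. The
quantity $\cL(m)$ is their length, plus a term for winding around the
sample. For a square loop of side $r$, $\cL\le5r$.

\stmt{Theorem 1}{\it Let $h>0$ and $T\ge0$ be arbitrary, fix $\Theta$,
and let $\lambda\ge1$ satisfy $L\le\xi e^\lambda$. With probability at
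least $1-Ce^{-2\lambda}$,
\begin{equation}
 F_\Theta(\theta+\vartheta_m)\ge F_\Theta(\theta)-C\lambda^{12}\cL(m)
 \quad\text{for all integer fields } m,
 \label{perim}
\end{equation}
and
\begin{equation}
 \max_{|\Theta'|\le2\pi}|F_{\Theta'}(\theta)-F_0(\theta)|\le C\lambda^{12}L .
 \label{twist}
\end{equation}}

Let $a_l\in[-\pi,\pi)$ be $(\nabla\phi+A)_l$ reduced modulo $2\pi$. A
plaquette carries a vortex when $da\ne0$ on it. Below, $o(1)$ tends to
zero as $h\to0$, uniformly in the other parameters.

\stmt{Theorem 2}{\it Let $h$ be smaller than some absolute constant, put
$\lambda=(\ln1/h)^{1/13}$, and suppose that
\[
 h^{-2}\le L\le h^{-2}e^{\lambda},\qquad 0\le T\le h^{3/2} .
\]

(i) Fix $\Theta$. With probability at least $1-Ce^{-2\lambda}$ over
$\theta$, the event that $|a_l|<h^{7/10}$ on every link has thermal
probability at least $1-\exp(-ch^{-1/10})$. At $T=0$ it holds in every
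ground state. On this event the sample contains no vortex.

(ii) With probability at least $1-Ce^{-2\lambda}$,
\[
 F_\pi-\min(F_0,F_{2\pi})\ge\big(\pi^2/2-o(1)\big)L .
\]

(iii) For $\Theta=0$, $\EE\langle|M|^2\rangle\le C(h^2L)^{-3/16}$.}
\medskip

The constant $\pi^2/2$ in (ii) is that of the pure model at $T=0$. Part
(iii) shows that (i) and (ii) cover sizes at which the magnetization has
already disappeared.

\section{The pinning energy of vortex loops}

Let $\cC$ be the class of functions $G(\theta)$ which are
$2\pi$-periodic and $6\xi^{-1/2}$-Lipschitz in each $\theta_x$, and for
which $G(\theta)-\frac12\|\nabla\theta\|^2$ is concave.

The free energy $F=F_\Theta$ belongs to $\cC$. It is clearly
$h$-Lipschitz in each variable. Substituting $\phi=\psi+\theta$ moves
$\theta$ into the exchange term. This shows that $F$ is also 6-Lipschitz,
and that $H_\theta(\psi+\theta)-\frac12\|\nabla\theta\|^2$ is concave in
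$\theta$. Concavity survives both $\min_\psi$ and
$-T\ln\int e^{-(\cdot)/T}d\psi$. Rotating the fields with the spins in
this way is the idea of Refs.~\onlinecite{AW90,DHP}.

The class $\cC$ is closed under shifts of $\theta$, addition of
constants, and infima that are bounded below. We will need the last
property, so our estimates are proved for every $G\in\cC$.

Fix $G\in\cC$ and $p\ge2$. Let $\|\cdot\|_p$ be the $L^p$ norm over
$\theta$. For a nonrandom field $\alpha$, define
\[
 D(\alpha)=\|G(\theta+\alpha)-G(\theta)\|_p ,\qquad
 N(\alpha)=\Big\|\sum_x\alpha_x\,\partial G/\partial\theta_x\Big\|_p .
\]
Since $\theta+\alpha$ has the same law as $\theta$, $D$ is even and
subadditive, and $D\le N$. It depends only on $\alpha$ modulo $2\pi$.
Concavity bounds $G(\theta\pm s\alpha)-G(\theta)$ from above by
$\pm s\,\alpha\cdot\partial G+\frac12s^2\|\nabla\alpha\|^2$. Hence
\begin{equation}
 N(\alpha)\le\frac2sD(s\alpha)+\frac s2\|\nabla\alpha\|^2
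 \qquad\text{for all } s>0 .
 \label{conc}
\end{equation}
Given the $\theta_x$ outside the support of $\alpha$, the variables
$G(\theta+\alpha)$ and $G(\theta)$ have equal means. The bounded
differences inequality\cite{McD89} then gives the Imry-Ma estimate
\begin{equation}
 D(\alpha)\le C\big(p\,|\mathrm{supp}\,\alpha|/\xi\big)^{1/2} .
 \label{im}
\end{equation}

A {\it scale} is a power of 2 between 1 and $L$. For a scale $r$, an
{\it $r$-bump} is a function $\omega$ supported in a cube of side $r$,
with $|\omega|\le1$ and $|\nabla\omega|\le1/r$. Let $y(r)$ be the
supremum of $N(\omega)/r$ over $r$-bumps. The Lipschitz bound, and
Eqns.~(\ref{conc}) and (\ref{im}) with the best $s$, give
\begin{equation}
 y(r)\le C\min\big\{r^2\xi^{-1/2},\ (pr/\xi)^{1/4}\big\} .
 \label{ysmall}
\end{equation}
At each scale $r$ we fix a partition of unity $\{\chi_z\}$ by tent
functions, with bounded overlap, each at most $C$ times an $r$-bump. It
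shows that $N(\alpha)\le CBr\,y(r)$ whenever $|\alpha|\le B$,
$|\nabla\alpha|\le B/r$, and $\alpha$ is supported in a cube of side $Cr$.

To go beyond $\xi$ we use periodicity. A smooth shift is equal, modulo
$2\pi$, to a random sawtooth function. We choose its steps so that their
contributions have independent signs at each scale.

\stmt{Lemma 1}{\it Let $w$ be a scale. Suppose that
$|\nabla\alpha|\le1/w$, and that the support of $\alpha$ is covered by
$n$ cubes of side $w$. With $j_\rho=\log_2(2w/\rho)$,
\[
 D(\alpha)\le Cw\sqrt{pn}\sum_{\text{scales }\rho\le w}j_\rho^{3/2}\,y(\rho).
\]}

\pf For each scale $\rho\le w$, tile the lattice by cubes $B$ of side
$\rho$. Attach to all these cubes independent variables $\eta_B$, uniform
on $[0,1]$, and let $\mathsf E$ be the average over them. Put
\[
 \zeta_\rho(x)=2\dist\Big(\sum_{B\text{ of side }\rho}
   \eta_B\,[1-\dist(x,B)/\rho]_+\,,\ \mathbb Z\Big).
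\]
One coefficient in the sum equals 1, so $\zeta_\rho(x)$ is uniform on
$[0,1]$. Also $|\nabla\zeta_\rho|\le C/\rho$. With $\gamma=\alpha/2\pi$,
and $\{\cdot\}$ the fractional part, define
\[
 U_\rho=\sum_{\rho\le\rho'\le w}\frac{\rho'}w\zeta_{\rho'},\qquad
 U=U_1,\qquad u=\{\gamma+U\}-\{U\} .
\]
Then $2\pi u\equiv\alpha$ modulo $2\pi$, so
$D(\alpha)\le2\pi\,\mathsf EN(u)$. The field $u$ vanishes wherever
$\alpha$ does. For $\rho\le w$ the term $\zeta_w$ makes $U_\rho(x)$
uniform modulo 1, and so $\mathsf Eu=0$.

Let $u_\rho$ be the conditional mean of $u$ given the variables of scales
$\rho'\ge\rho$. Thus $u_1=u$ and $u_{2w}=0$. We have
$u_\rho=f_\rho(\gamma+U_\rho)-f_\rho(U_\rho)$, where
$f_\rho(t)=\mathsf E\{t+U(x)-U_\rho(x)\}$ does not depend on $x$. For
$\rho\ge2$ this average includes one over an interval of length
$\rho/2w$, so $f_\rho$ is $(2w/\rho)$-Lipschitz. The gradients of
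$U_\rho$ and $\gamma+U_\rho$ are at most $Cj_\rho/w$. The increment
$\delta_\rho=u_\rho-u_{2\rho}$ therefore obeys $|\delta_\rho|\le2$ and
$|\nabla\delta_\rho|\le Cj_\rho/\rho$. (For $\rho=1$ the second bound
follows from the first.) With the partition of unity at scale $\rho$,
\[
 N(\chi_z\delta_\rho)\le Cj_\rho\,\rho\,y(\rho) .
\]

At most $Cn(w/\rho)^3$ of the $\chi_z$ meet the support of $\alpha$. Call
such a $z$ marked if $U_{2\rho}$ or $\gamma+U_{2\rho}$ comes within
$2\rho/w$ of an integer on the support of $\chi_z$. By the gradient bound
and uniformity modulo 1, this has probability at most $Cj_\rho\rho/w$.
For $\rho=w$ that bound is trivial. Since $0\le U-U_{2\rho}<2\rho/w$, the
coarser variables already determine $u$ near an unmarked $z$, and there
$\chi_z\delta_\rho=0$.

Given the coarser variables, the functions $\chi_z\delta_\rho$ have mean
zero. Each depends only on nearby $\eta_B$, so they split into a bounded
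number of independent families. For independent centered elements $Z_k$
of $L^p$, symmetrization and Khintchine's inequality give\cite{LT91}
$\mathsf E\|\sum Z_k\|_p\le C(p\sum\mathsf E\|Z_k\|_p^2)^{1/2}$. Hence
\[
 \mathsf EN(\delta_\rho)\le C\sqrt p\;j_\rho\,\rho\,y(\rho)
 \big[n(w/\rho)^3\,j_\rho\,\rho/w\big]^{1/2}.
\]
Summing over $\rho$ proves the lemma.\eop

Lemma 1 and Eqn.~(\ref{conc}) now close on each other. This is the step
which is special to three dimensions.

\stmt{Lemma 2}{\it Let $\lambda\ge1$ and $L\le\xi e^\lambda$. Then
$y(r)\le Cp\lambda^5$ for all $r$. For $\alpha$ as in Lemma 1,
$D(\alpha)\le Cp^{3/2}\lambda^{15/2}\,w\sqrt n$.}

\pf Let $y_*=\max\{p^{1/4},\max_ry(r)\}$ and
$\sigma=\sqrt p\,\lambda^{5/2}y_*$. In the sum of Lemma 1, the scales
$\rho\le\xi$ contribute at most $Cp^{1/4}\lambda^{3/2}$, by
Eqn.~(\ref{ysmall}) and $j_\rho\le C\lambda+\log_2(\xi/\rho)$. There are
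at most $C\lambda$ other scales, and each has $j_\rho\le C\lambda$. Thus
$D(\alpha)\le C\sigma w\sqrt n$.

Let $s$ be the largest power of 2 with $s\le\sigma^{2/3}$, and let
$\omega$ be an $r$-bump. If $s\le r$, apply the last bound to $s\omega$,
with $w=r/s$ and $n=s^3$. It gives $D(s\omega)\le C\sigma r\sqrt s$. By
Eqn.~(\ref{conc}),
\[
 y(r)\le C(\sigma/\sqrt s+s)\le C\sigma^{2/3} .
\]
If $r<s$, Eqn.~(\ref{ysmall}) and $p\le\sigma^2$ give the same bound. So
$y_*\le Cp^{1/3}\lambda^{5/3}y_*^{2/3}$. As $y_*$ is finite, it follows
that $y_*\le Cp\lambda^5$ and $\sigma\le Cp^{3/2}\lambda^{15/2}$.\eop

Fix nested grids on the dual lattice, one of spacing $r$ for each scale
$r$. An {\it $r$-square} $S$ is a face of the grid of spacing $r$. There
are $3(L/r)^3$ of them, and the three $L$-squares are closed planes. Let
$m_S$ be the indicator of the links which pierce $S$, and let
$\vartheta_S=\vartheta_{m_S}$. A 1-square corresponds to a single link.

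\stmt{Lemma 3}{\it For an $r$-square $S$,
\begin{equation}
 D(\vartheta_S)\le Cr\times
 \begin{cases}\sqrt p\,(r/\xi)^{1/4}, & r\le\xi,\\
   p^{3/2}\lambda^{19/2}, & r>\xi.\end{cases}
 \label{square}
\end{equation}
If $r=1$ and $h\le1$, then also $N(\vartheta_S)\le Cp^{1/4}h^{5/7}$.}

\pf Let $t=1+\dist(x,S)$. Summing the bounds on $\Gamma$ over $S$ gives
$|\vartheta_S|\le C\ln(4r/t)$ and $|\nabla\vartheta_S|\le C/t$ for
$t\le2r$. For $t\ge r$ it gives $|\vartheta_S|\le Cr^2/t^2$ and
$|\nabla\vartheta_S|\le Cr^2/t^3$. Using piecewise linear cutoffs in $t$,
write $\vartheta_S=\sum_w\alpha_w$ as a sum over scales, with $\alpha_w$
supported where $w/2\le t\le2w$. For $w\le r$ that support is covered by
$C(r/w)^2$ cubes of side $w$. There are three cases.

For $w\le\min(r,\xi)$, Eqn.~(\ref{im}) gives
$D(\alpha_w)\le Cr\sqrt{pw/\xi}$.

For $\xi<w\le r$ we have $|\nabla\alpha_w|\le C\lambda/w$. Dividing
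$\alpha_w$ into $C\lambda$ equal parts and using Lemma 2 gives
$D(\alpha_w)\le Cp^{3/2}\lambda^{17/2}r$. There are at most $C\lambda$
such scales.

For $w>r$ we have $D(\alpha_w)\le N(\alpha_w)\le Cr^2y(w)/w$. Here we
bound $y$ by Eqn.~(\ref{ysmall}) if $r\le\xi$, and by Lemma 2 otherwise.

Adding these proves Eqn.~(\ref{square}). When $r=1$ the bound on
$N(\alpha_w)$ holds for every $w$. Then Eqn.~(\ref{ysmall}) gives
$N(\vartheta_S)\le C\sum_w\min\{hw,\,p^{1/4}h^{1/2}w^{-3/4}\}$.
Splitting this sum at $w=h^{-2/7}$ proves the last claim.\eop

There are exponentially many loops, and Lemma 3 is too weak for a union
bound over all of them. The closure of $\cC$ under minima makes such a
bound unnecessary.

\stmt{Lemma 4}{\it Let $\alpha_1,\dots,\alpha_k$ be shifts, with numbers
$c_j>0$ and $p_j\ge2$. Suppose that $D(\alpha_j)\le c_j/3$, with $p=p_j$,
for every $G\in\cC$. Then, with probability at least
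$1-2\sum_je^{-p_j}$,
\[
 F\Big(\theta+\sum_jn_j\alpha_j\Big)\ge F(\theta)-\sum_j|n_j|c_j
 \qquad\text{for all } n\in\mathbb Z^k .
\]}

\pf Put $G(\theta)=\min_n[F(\theta+\sum n_j\alpha_j)+\sum|n_j|c_j]$. The
minimum is attained because $F$ is bounded, and $G\in\cC$. If the claim
fails at $\theta$, a minimizer has some $n_j\ne0$. Moving that $n_j$ one
step toward zero shows that $G(\theta\pm\alpha_j)\le G(\theta)-c_j$, with
the sign of $n_j$. By Markov's inequality, each of these $2k$ events has
probability at most $3^{-p_j}$.\eop

It remains to build every loop from squares. We use polygons of
increasing coarseness, as in the deformation argument of Federer and
Fleming.\cite{FF60}

\stmt{Lemma 5}{\it Let $m$ be an integer link field. There is an integer
field $m'$ with $dm'=dm$ and $\cL(m')\le C|dm|_1$. Moreover
$m=\nabla k+\sum_Sn_Sm_S$, where $k$ and the $n_S$ are integer valued,
and the $|n_S|$ of the $r$-squares sum to at most $C\cL(m)/r$ for each
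$r$.}

\pf Write $dm$ as a sum of closed walks of total length $|dm|_1$. Lift
one of them to a path $x_0,\dots,x_t$ in $\mathbb Z^3$. For each scale
$r$, round the points $x_0,x_r,x_{2r},\dots,x_t$ down to the grid of
spacing $r$, and join consecutive ones by shortest grid paths. This gives
a closed walk $W_r$ on the torus. The walk $W_1$ is the original one, and
$W_r=0$ for $r>t$.

For $r\le t$ and $r<L$, connect the two roundings of each point used by
both $W_r$ and $W_{2r}$. This cuts $W_r-W_{2r}$ into at most $t/r$ closed
walks in $\mathbb Z^3$, each made of a bounded number of grid steps. Each
bounds a bounded number of $r$-squares. The sum of the $W_L$ over all
walks lies on three coordinate circles. It is homologous to the boundary
$dm$, so it vanishes.

The sum $m'$ of all the squares thus has $dm'=dm$, and uses at most
$C|dm|_1/r$ squares of side $r$. Hence $|m'|_1\le CL|dm|_1$, which gives
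the first claim. The curl-free field $m-m'$ is an integer gradient plus
$L(\bar m-\bar m')_\mu$ copies of the $L$-square normal to each direction
$\mu$. These numbers are at most $C\cL(m)/L$ in size.\eop

\noindent{\it Proof of Theorem 1.} Apply Lemma 4 to all the
$\vartheta_S$. For an $r$-square take $p_r=5\lambda+4[\ln(\xi/r)]_+$ and
$c_S=Y_rr$, where
\begin{equation}
 Y_r=C\sqrt{p_r}\,(r/\xi)^{1/4}\quad(r\le\xi),\qquad
 Y_r=C\lambda^{11}\quad(r>\xi).
 \label{costs}
\end{equation}
Lemma 3 permits this choice. The failure probability is at most
$6\sum_r(L/r)^3e^{-p_r}\le Ce^{-2\lambda}$, and
$\sum_rY_r\le C\lambda^{12}$. An integer gradient changes $\vartheta_m$
only by a constant and by multiples of $2\pi$, which leaves $F$
unchanged. So Lemma 5 gives Eqn.~(\ref{perim}).

A change of variables shows that
$F_{\pm2\pi}(\theta)=F_0(\theta\pm2\pi x_1/L)$. These shifts are of the
form $\vartheta_m$ with $\cL(m)=L$, up to a constant and modulo $2\pi$.
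Thus Eqn.~(\ref{perim}) at $\Theta=0$ gives
$F_{\pm2\pi}\ge F_0-C\lambda^{12}L$. The function
$f(\Theta)=F_\Theta-L\Theta^2/2$ is concave. If such a function has
$f(\pm2\pi)\ge f(0)-B$ with $B\ge0$, it stays within $B$ of $f(0)$ on
$[-2\pi,2\pi]$. This proves Eqn.~(\ref{twist}).\eop

\section{Results for weak random fields}

We now assume the hypotheses of Theorem 2. We will remove the vortices
from a configuration by rotating the spins and the random fields
together. This adapts the Peierls argument of Ding and Zhuang\cite{DZ24}
for discrete spins, which builds on Ref.~\onlinecite{FFS84}. Set
\[
 \epsilon=h^{7/10},\qquad R=(\ln1/h)^{0.95},
\]
and let $K$ be the smallest power of 2 with $K\ge(\ln1/h)^{0.98}$. As
$h\to0$,
\begin{equation}
 \lambda^{12}\ll R\ll K,\qquad K^K=h^{-o(1)},\qquad
 \epsilon^3L\to0,\qquad \epsilon L\gg R .
 \label{params}
\end{equation}

For a configuration $\phi$, write $a=\nabla\phi+A+2\pi n$, with $n$ an
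integer field. Its vortices are $q=dn$. The field $b=\Pi a=2\pi\Pi n$
depends only on $q$, and we put $E=\|b\|^2$. Since $db=2\pi q$ and $q$ is
an integer field, $|q|_1\le\|q\|^2\le CE$.

Long vortex lines carry an extra logarithm in their energy. The next
lemma is a lattice form of this fact, in the spirit of the Jacobian
estimate of Jerrard and Soner.\cite{JS02}

\stmt{Lemma 6}{\it There is an integer field $m_1$, depending only on
$q$, with $|m_1|_1\le CK^{2K}E$ and $|q-dm_1|_1\le CE/K$.}

\pf Let $\ell=K^j$, with $1\le j\le K$. For one orientation of
plaquettes, let $z(x)$ be the sum of $q$ over the $\ell\times\ell$ square
with corner $x$. Let $\tilde z$ be the average of $z$ over the in-plane
translations by $\{0,\dots,\ell/K-1\}^2$. Each translation changes at
most $C\ell^2/K$ plaquettes of the square, so
$|z-\tilde z|_1\le C\ell^2|q|_1/K$. Because $z$ is an integer,
$|z|\le4\tilde z^2+2|z-\tilde z|$. Therefore
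\[
 \ell^{-2}|z|_1\le4\ell^{-2}\|\tilde z\|^2+CE/K .
\]

Now $2\pi z$ is the circulation of $b$ around the square. If $\kappa$ is
the length of the in-plane wave vector, the Fourier transforms obey
\[
 \ell^{-1}|\widehat{\tilde z}|\le
 C\min\{1,\ell\kappa\}\min\{1,K/\ell\kappa\}\,|\hat b| .
\]
The squares of these multipliers have a bounded sum over $j$. Hence the
sum of $\ell^{-2}\|\tilde z\|^2$ over $j$ and over the three orientations
is at most $CE$. So there is one $j$ for which $\ell^{-2}|z|_1\le CE/K$
in all three orientations.

Tile the dual lattice by blocks of side $\ell$. Averaging over the
$\ell^3$ positions of the tiling, we find one with
$\ell\sum_{\rm faces}|z|\le CE/K$. Choose a reference site at the same
place in every block. Delete each step of $q$ inside a block. Replace
each step between two blocks by the straight path between their reference
sites. The new cycle $q'$ has $|q'|_1\le\ell\sum_{\rm faces}|z|$.

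Join each site to the reference site of its block by a fixed path. A
step, its replacement and the two joining paths form a closed walk which
bounds at most $C\ell^2$ unit squares. The joining paths cancel in the
sum, because $q$ is a cycle. Thus $q-q'=dm_1$ with
$|m_1|_1\le C\ell^2|q|_1$.\eop

We must also handle the anharmonicity of the cosine. Let $g$ be $a$
rounded toward zero to a multiple of $\epsilon$, and let $s=a-g$. Then
$|s_l|<\epsilon$ and $|g|_1\le\|g\|^2/\epsilon$. Call $(g,q,\bar a)$ the
{\it label} of $\phi$.

\stmt{Lemma 7}{\it To each label one can assign a shift $\alpha$ and a
number $Q\ge\|g\|^2+E$, such that every $\phi$ with this label satisfies
\begin{equation}
 H_{\theta-\alpha}(\phi-\alpha)\le H_\theta(\phi)-Q/40 .
 \label{release}
\end{equation}
With probability at least $1-Ce^{-2\lambda}$, for all labels at once,
\begin{equation}
 F(\theta-\alpha)\ge F(\theta)-Q/200 .
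 \label{pay}
\end{equation}}

\pf Take $m_1$ from Lemma 6. By Lemma 5 there is an $m_2$ with
$dm_2=q-dm_1$ and $\cL(m_2)\le CE/K$. Put $m=m_1+m_2$. Then $dm=q$, and
$L^2|\bar m|\le CE/K$ by Eqn.~(\ref{params}).

Call the label {\it small} if $E+V|\bar a|^2\le R^2L$, and in that case
set $Q=\|g\|^2+E$. Otherwise call it {\it large}, and set
$Q=\|g\|^2+E+V|\bar a|^2$. For a large label we add closed planes to
$m_2$, and hence to $m$, until $|\bar a-2\pi\bar m|\le C/L$. This adds at
most $C(E/K+L^2|\bar a|+L)$ to $\cL(m_2)$. Here $L\le Q/R^2$ and
$L^2|\bar a|\le\sqrt{LQ}\le Q/R$. So in both cases
\begin{equation}
 \cL(m_2)+L^2|\bar m|\le CQ/R .
 \label{msize}
\end{equation}
The shift is $\alpha=\Phi(g-2\pi m)$.

To prove Eqn.~(\ref{pay}), apply Lemma 4 to the squares, with the costs
of Eqn.~(\ref{costs}), together with the $3V$ shifts $\epsilon\Phi(m_S)$
for 1-squares $S$. For the latter take $p=10\ln L$. Since $5/7>7/10$,
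Lemma 3 allows them the cost $o(\epsilon^2)$. The failure probability is
still at most $Ce^{-2\lambda}$. Express $g$ by these new shifts, $m_1$ by
1-squares, and $m_2$ by Lemma 5. Since $Y_1=h^{1/2-o(1)}$, the total cost
is at most
\[
 o(\epsilon)|g|_1+Y_1|m_1|_1+C\lambda^{12}\cL(m_2)=o(Q) .
\]

To prove Eqn.~(\ref{release}), note that the field term of $H$ does not
change. Modulo $2\pi$, the link angles become $a-\nabla\alpha\equiv s-v$,
where $v=P(2\pi m-g)$. We have $\Pi v=b-\Pi g=\Pi s$ and
$\bar v=2\pi\bar m-\bar g$. On each link,
\[
 \cos s-\cos a=2\sin\frac{a+s}2\sin\frac g2\ge\frac{g^2}8,\qquad
 \cos(s-v)-\cos s\ge sv-\frac{v^2}2-\epsilon^3|v| .
\]
Summing, the energy decreases by at least
\begin{equation}
 \frac18\|g\|^2+\frac12\|b-\Pi g\|^2
 +\frac V2\Big(|\bar a-\bar g|^2-|\bar a-2\pi\bar m|^2\Big)
 -\epsilon^3|v|_1 .
 \label{gain}
\end{equation}
The bounds on $\Gamma$ give $|b|_1\le CL|q|_1$ and
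$|Pg|_1\le C|g|_1\ln L$. With Eqn.~(\ref{msize}), the last term has size
at most $C(\epsilon^3L+\epsilon^2\ln L)Q=o(Q)$.

We also have $\|b-\Pi g\|^2\ge\frac12E-\|\Pi g\|^2$,
$|\bar a-\bar g|^2\ge\frac12|\bar a|^2-|\bar g|^2$, and
$\|\Pi g\|^2+V|\bar g|^2\le\|g\|^2$. For a large label, lower the
coefficients of $\|b-\Pi g\|^2$ and $V|\bar a-\bar g|^2$ to $1/16$. Then
expression (\ref{gain}) is at least $Q/32-CL-o(Q)$, and $L=o(Q)$.

For a small label, the first two terms are at least $Q/32$ in the same
way. Now $|\bar a|\le R/L$, $E\le R^2L$ and $L^2|\bar m|\le CE/K$. So the
third term is at least
\[
 -V|\bar a|\big(|\bar g|+2\pi|\bar m|\big)-2\pi^2V|\bar m|^2
 \ge-C\Big(\frac R{\epsilon L}+\frac RK+\frac{R^2}{K^2}\Big)Q=-o(Q).
\]
This proves Eqn.~(\ref{release}) in both cases.\eop

\noindent{\it Proof of Theorem 2(i).} Suppose that Eqn.~(\ref{pay})
holds. At $T=0$, Lemma 7 shows that a ground state has $Q=0$, and hence
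$g=0$.

For $T>0$, restrict the integral which defines $F(\theta-\alpha)$ to the
configurations $\phi-\alpha$, where $\phi$ has a given label. Lemma 7
then shows that this label has thermal probability at most $e^{-Q/50T}$.
If $(g,q)$ has $k\ge1$ nonzero entries, then $Q\ge c\epsilon^2k$. The
mean $\bar a$ takes at most $(V+1)^3$ values, so there are at most
$(V+1)^3(CV/\epsilon)^k\le h^{-Ck}$ such labels. Since
$\epsilon^2/T\ge h^{-1/10}$, the sum over $k\ge1$ is at most
$\exp(-ch^{-1/10})$.

Finally, $g=0$ means that every $|a_l|<\epsilon$. Then $da$, which is a
multiple of $2\pi$, vanishes.\eop

\noindent{\it Proof of Theorem 2(ii).} Take $\Theta=\pi$ and a
configuration with $g=0$. The integer field $n$ is curl-free, so
$\bar a_1\in(\pi+2\pi\mathbb Z)/L$. The sum of $\sin a_l$ over the links
in direction 1 therefore has size at least $\pi L^2-\epsilon^3L^3$.
Change $\Theta$ by $\pm\pi$, with the sign opposite to that of this sum.
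By Taylor's formula, the energy decreases by at least
\[
 \frac\pi L(\pi L^2-\epsilon^3L^3)-\frac{\pi^2}2L
 =\Big(\frac{\pi^2}2-o(1)\Big)L .
\]
This settles $T=0$. For $T>0$, part (i) shows that one of the two signs
occurs with thermal probability at least $1/3$. Restricting to it costs
at most $T\ln3$ in free energy.\eop

The proof of (iii) combines classical forms of the Bogoliubov
inequality\cite{Mer67} and the Schwartz-Soffer inequality.\cite{SS85} We
have not tried to optimize its exponent.

\medskip\noindent{\it Proof of Theorem 2(iii).} Let $T>0$, and let
$\Var$ be the thermal variance. For a vector field
$X=\sum_xf_x\,\partial/\partial\theta_x$, we have
$X\langle B\rangle=\langle XB\rangle-T^{-1}\mathrm{Cov}(B,XH)$.

First take $B=\sum_xf_x\sin(\phi_x-\theta_x)$, where $f_x$ is a real
function of $\theta_x$ with $|f_x|,|f_x'|\le1$. Then $XH=-hB$ and
$|XB|\le2V$. Integration by parts gives
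$\EE X\langle B\rangle=-\EE[\langle B\rangle\sum_xf'_x]\le V^{3/2}$,
because the $f_x'$ are independent with mean zero. Thus
$\EE\Var B\le3TV^{3/2}/h$. We apply this to the real and imaginary parts
of
\[
 \mu_k=V^{-1}\sum_xe^{ik\cdot x}e^{i\theta_x}\sin(\phi_x-\theta_x),
\]
and obtain $\EE\Var\mu_k\le6T/(h\sqrt V)$. Note that
$\sum_k|\mu_k|^2\le1$.

Next let $X=\sum_xu_x(\partial/\partial\phi_x+\partial/\partial\theta_x)$,
with $u$ nonrandom. For any smooth $B(\phi,\theta)$, invariance of both
integrations under shifts gives
$\EE\langle XB\rangle=T^{-1}\EE\,\mathrm{Cov}(B,XH)$. For real $u$, the
choice $B=XH$ yields
$T^{-1}\EE\Var(XH)=\EE\langle X^2H\rangle\le\|\nabla u\|^2$. Hence, for
complex $u$,
\[
 |\EE\langle XB\rangle|\le2\|\nabla u\|\,(T^{-1}\EE\Var B)^{1/2}.
\]
Choose $u_x=e^{-ik\cdot x}$ and $B=\mu_k\mu_0^*$. Then
$XB=i(|\mu_0|^2-|\mu_k|^2)$ and $\Var B\le2\Var\mu_k+2\Var\mu_0$. So
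\[
 \EE\langle|\mu_0|^2\rangle\le\EE\langle|\mu_k|^2\rangle
   +C|k|L\,(h^2L)^{-1/4}.
\]
Average this over $k\in(2\pi/L)\{0,\dots,\nu-1\}^3$, with
$\nu=\lceil(h^2L)^{1/16}\rceil$. The result is
$\EE\langle|\mu_0|^2\rangle\le C(h^2L)^{-3/16}$. It extends to $T=0$ by
taking the limit: wherever $F$ is differentiable, all ground states have
the same $\sin(\phi_x-\theta_x)$, and so the same $\mu_0$.

Lastly, $M=2i\mu_0+V^{-1}\sum_xe^{i(2\theta_x-\phi_x)}$. Tile the lattice
by blocks of side $\ell\asymp h^{-1/4}$. When $g=0$, the last term is at
most $C\ell\epsilon$ plus the average over blocks of
$|\ell^{-3}\sum e^{2i\theta_x}|$. The mean square of this bound is at
most $Ch^{3/4}$. By (i), the event $g\ne0$ has total probability at most
$Ce^{-2\lambda}\le C(h^2L)^{-2}$. Both errors are smaller than the stated
bound.\eop

\section{Discussion}

Theorem 2 separates two properties which were linked in
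Ref.~\onlinecite{Fis07}. The magnetization disappears beyond $\xi$, as
Imry and Ma predicted. But the sample does not break up into independent
domains of that size. It remains one rigid object, with well-defined
winding numbers, up to a length larger than $\xi$ by a factor which
exceeds every power of $\ln\xi$. This confirms, for finite periodic
samples at low temperature, the separation of the vortex and pinning
lengths proposed by Gingras and Huse.\cite{GH96} No Griffiths singularity
is needed to produce it.

It was also doubted in Refs.~\onlinecite{Fis07,Fis19} that the twist
energy scales as $L^{d-2}$ once translation invariance is broken.
Equation~(\ref{twist}) shows that in 3D it is at most $L$ times a power
of $\ln L$. This holds for individual samples at all $h$ and $T$, with no
interchange of limits. Theorem 2(ii) supplies a lower bound of order $L$
in its range.

We have not proved a phase transition in infinite volume. Our bound on
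the pinning energy per unit length is $\lambda^{12}$, and it eventually
overtakes the logarithmic line tension. Fisher's analysis\cite{DSF97}
predicts that the true gain never does. A proof for all $L$ would need a
sharper form of Eqn.~(\ref{perim}). It would also have to allow for the
rare small loops which a sufficiently large sample should contain. In
addition, Theorem 2 is asymptotic in $h$ and is restricted to low $T$, so
it does not cover the simulated values $h=1$ and 2. Theorem 1 does cover
them, with constants which we have not evaluated.

\section{Summary}

We have shown that the pinning energy available to vortex loops in the 3D
random field $XY$ model obeys a perimeter law, up to logarithms,
uniformly over all loops and for all $h$ and $T$. For weak fields and
$T\le h^{3/2}$, this implies that the equilibrium state is free of
vortices and fully stiff up to $L=h^{-2}\exp[(\ln1/h)^{1/13}]$. Its
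magnetization tends to zero as $h^2L\to\infty$ within this range.

\end{document}
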